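\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}

\title{Higher bifurcation currents of complex H\'enon maps have full support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\lo}{{\lambda_0}}
\newcommand{\La}{\Lambda}
\newcommand{\hK}{\widehat{K}}
\newcommand{\jm}{\mathfrak{m}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\itm}{\item[-]}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\Bif}{Bif}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\area}{Area}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

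\begin{document}

\begin{abstract}
Consider a holomorphic family of moderately dissipative complex H\'enon maps, and let $T=dd^c\chi$, where $\chi$ is the positive Lyapunov exponent of the measure of maximal entropy. We prove that the support of every non-zero power $T^k$ is the whole bifurcation locus, and that it is the closure of the set of parameters with $k$ independent homoclinic tangencies. In particular, in the space of H\'enon maps of degree $d$ with $0<|\mathrm{Jac}|<d^{-2}$, the bifurcation measure charges every neighborhood of every bifurcation parameter. This is the opposite of what happens for polynomials in one variable.
\end{abstract}

\maketitle

\section*{Introduction}

In a holomorphic family of rational maps of the Riemann sphere, the bifurcation locus is the support of the current $T=dd^c\chi$, where $\chi$ is the Lyapunov exponent of the measure of maximal entropy (DeMarco \cite{demarco}). The powers $T^k$, introduced by Bassanelli and Berteloot \cite{basber}, sort bifurcations by their order. By a theorem of Dujardin \cite{supports} and a converse due to Buff and Epstein \cite{buff-epstein} (see also Gauthier \cite{gauthier}), $\supp(T^k)$ is the closure of the set of parameters where $k$ critical points land transversely on repelling cycles. These supports are in general distinct. For cubic polynomials, $\supp(T)$ is unbounded and $\supp(T^2)$ is compact \cite{preper}. In this paper we determine the supports of the currents $T^k$ for complex H\'enon maps, and we find that the hierarchy collapses.

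By a {\em H\'enon map} we mean a composition of automorphisms of $\cc^2$ of the form $(x,y)\mapsto (P(x)-ay,x)$, with $a\neq0$ and $P$ monic of degree at least $2$. In a {\em family} $(f_\la)_{\la\in\La}$, the degrees of the factors are fixed, their product is denoted by $d$, and the coefficients are holomorphic on the connected manifold $\La$. The positive Lyapunov exponent $\chi(\la)$ of the measure of maximal entropy is plurisubharmonic (psh) and continuous \cite{bs3, continuity}, so all powers of $T=dd^c\chi$ are defined. Following Dujardin and Lyubich \cite{dl}, we say that the family is {\em stable} near $\lo$ if no periodic point changes type there, we denote by $\Bif$ the set of the remaining parameters, and we call the family {\em moderately dissipative} if $\abs{\Jac f_\la}<d^{-2}$ throughout.

A H\'enon map has no critical points. The counterpart of a critical point landing on a repelling cycle is a {\em homoclinic tangency}, that is, a tangency between the stable and unstable manifolds of a saddle periodic point. Given such a tangency at $\lo$, the nearby parameters at which the two local pieces remain tangent are the zeros of a holomorphic function. We call this germ of analytic set the {\em locus} of the tangency. We say that $k$ tangencies at $\lo$ are {\em independent} if their loci intersect in codimension $k$. For $k=1$ we speak of a {\em non-persistent} tangency.

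\begin{thm}\label{thm:main}
Let $(f_\la)_{\la\in\La}$ be a moderately dissipative family of H\'enon maps, and let $k\geq1$ be such that $T^k\neq0$. Then
$$\supp(T^k)=\Bif,$$
and the parameters with $k$ independent homoclinic tangencies are dense in this set.
\end{thm}

The main step is an analogue of the criterion of Buff, Epstein and Gauthier. It needs no assumption on the Jacobian.

\begin{thm}\label{thm:criterion}
In any family of H\'enon maps, a parameter with $k$ independent homoclinic tangencies belongs to $\supp(T^k)$.
\end{thm}

Together these results give the two-dimensional version of the description obtained in \cite{supports}.

\begin{cor}
In a moderately dissipative family, for every $k\geq1$, $\supp(T^k)$ is the closure of the set of parameters with $k$ independent homoclinic tangencies.
\end{cor}

In the standard parameter spaces, the top power of $T$ does not vanish.

\begin{thm}\label{thm:henon}
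Consider the $d$-dimensional family $(x,y)\mapsto(P(x)-ay,x)$, where $P$ is monic and centered of degree $d$ and $0<\abs a<d^{-2}$. The support of the bifurcation measure $T^d$ is the bifurcation locus, which is non-empty. The same holds for the measure $T^{d-1}$ in each slice where $a$ is fixed.
\end{thm}

Such a collapse was proved for polynomial skew products by Astorg and Bianchi \cite{astorg-bianchi}, and the corresponding question for groups of M\"obius transformations was raised by Deroin and Dujardin \cite{kleinian}. That one tangency breeds others is a principle due to Gonchenko, Shilnikov and Turaev \cite{gst}, which was studied for complex H\'enon maps in \cite{degenerate}. The new difficulty is to turn tangencies into Monge-Amp\`ere mass. In one variable, $T$ is a sum of positive currents attached to the critical points, and no such decomposition is at our disposal. Nor can one reduce to $k=1$ by restricting to curves, since a continuous solution of $(dd^c\chi)^k=0$ need not be harmonic along a disk through a given point.

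We proceed instead by perturbing the derivative cocycle. This produces psh competitors for $\chi$, and shows that where $\chi$ is a maximal psh function, the angle between the stable and unstable directions obeys a minimum principle on average. Near a tangency we localize this average to orbits that spend a long time near the saddle, and we show that it jumps along the locus of the tangency. It follows that $\chi$ is still maximal on this locus, and Theorem \ref{thm:criterion} is obtained by induction.

The bound $d^{-2}$ enters only through the theorem of Dujardin and Lyubich that non-persistent tangencies are dense in $\Bif$. Our proof of Theorem \ref{thm:main} applies to every family with $\abs{\Jac}<1$ that has this property.

\medskip

Section \ref{sec:prel} collects known facts. In \S\ref{sec:transversality} we prove a quantitative transversality theorem for the stable and unstable directions, from which the minimum principle is deduced in \S\ref{sec:principle}. Theorem \ref{thm:criterion} is proved in \S\ref{sec:tangency}, Theorem \ref{thm:main} in \S\ref{sec:main} and Theorem \ref{thm:henon} in \S\ref{sec:henon}.

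\section{Preliminaries on H\'enon maps}\label{sec:prel}

We normalize $dd^c$ so that $dd^c\log\abs z=\delta_0$ in $\cc$. We write $\dd_r=\set{\abs z<r}$ and $\dd=\dd_1$. The letters $C,c$ denote positive constants which may change from line to line, and we often omit $\la$ from the notation.

The Green functions $G^\pm=\lim d^{-n}\log^+\norm{f^{\pm n}}$ are continuous and psh in $(\la,z)$, pluriharmonic where positive, and $G^\pm\circ f=d^{\pm1}G^\pm$ \cite{bs1}. The set $\hK=\set{G^+=G^-=0}\subset\La\times\cc^2$ is invariant and proper over $\La$. The measure of maximal entropy $\mu_\la=dd^cG^+_\la\wedge dd^cG^-_\la$ is ergodic, with Lyapunov exponents $\chi\geq\log d$ and $\log\abs{\Jac}-\chi\leq-\log d$ \cite{bs3}. We denote by $e^u,e^s$ unit vectors in the Oseledets directions, and by
$$\sigma=\abs{\det(e^u,e^s)}$$
the sine of their angle. We will use the following facts.
\begin{itemize}
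\item[(H1)] If $w$ is continuous and psh near $\hK$, then $\la\mapsto\int w\,d\mu_\la$ is continuous and psh. Indeed the $\mu_\la$ are the slices of the positive closed current $dd^cG^+\wedge dd^cG^-$, which is supported on $\hK$.
\item[(H2)] The map $f^n$ has $d^n$ fixed points, counted with multiplicity. For every $\e>0$, all but $o(d^n)$ of them are saddles whose unstable multiplier $u$ satisfies $\abs{\frac1n\log\abs u-\chi}<\e$ \cite{bls2}.
\item[(H3)] For any saddles $p,p'$, possibly equal, $W^u(p)$ and $W^s(p')$ have a transverse intersection point other than $p$ \cite[\S 9]{bls}.
\item[(H4)] In a moderately dissipative family, every point of $\Bif$ is a limit of parameters with a non-persistent homoclinic tangency. This is the main theorem of \cite{dl}; the tangencies constructed there are non-persistent.
\end{itemize}
By (H2), $\chi$ is pluriharmonic where the family is stable. Thus $\supp(T^k)\subset\supp(T)\subset\Bif$.

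\subsection*{Approximating curves}
For $\abs\zeta=1$, we call $f^i(\set{y=\zeta})$ an {\em unstable curve of generation $i$}, and $f^{-j}(\set{x=\zeta})$ a {\em stable curve of generation $j$}. Put
$$G_i^-=d^{-i}\log^+\abs{y\circ f^{-i}},\qquad G_j^+=d^{-j}\log^+\abs{x\circ f^j},\qquad \mu_{i,j}=dd^cG_i^-\wedge dd^cG_j^+.$$
The unstable curves $\Gamma$ of generation $i$ are pairwise disjoint, and $dd^cG_i^-$ is the average of $d^{-i}[\Gamma]$ over $\zeta$. The following properties, and their analogues for stable curves, are standard consequences of the filtration of $\cc^2$ described in \cite{bs1}. They hold locally uniformly in $\la$.
\begin{itemize}
\itm The curve $\Gamma$ is the image of a polynomial embedding of $\cc$ of degree $d^i$, so its area in a fixed ball is $O(d^i)$. At $z=(x,y)\in\Gamma$ we have $\norm z\leq C(1+\abs{x\pm y})$, and $\norm{f^{-n}(z)}\leq C(1+\norm z)$ for $0\leq n\leq i$.
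\itm On a fixed large ball, $\abs{G^-_i-G^-}\leq Cd^{-i}$ and $G_i^-$ has Lipschitz constant at most $C^{i+1}$. Hence the $G_i^\pm$ are uniformly $\gamma$-H\"older there, for some $\gamma\in(0,1)$.
\itm The $\mu_{i,j}$ are probability measures carried by a fixed ball, and $\mu_{i,j}\to\mu$ as $i,j\to\infty$.
\end{itemize}
Recall that the Laplacian of a $\gamma$-H\"older subharmonic function gives mass $O(r^\gamma)$ to disks of radius $r$.

\subsection*{Passages near a saddle}
Let $p$ be a saddle of $f_\lo$. Taking an iterate changes neither $\mu$ nor $\sigma$, and multiplies $\chi$ by a constant. So we assume that $p$ is fixed, with multipliers $\abs u>1>\abs s$. Straightening the local invariant manifolds and rescaling, we get coordinates $(\xi,\eta)$ near $p$, holomorphic in $\la$ near $\lo$, such that on $\dd_4^2$
$$f(\xi,\eta)=(u\xi e^{\phi_1},s\eta e^{\phi_2}),\qquad\abs{\phi_1}+\abs{\phi_2}\leq\e_0(\abs\xi+\abs\eta),$$
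with $\e_0$ as small as we wish. A {\em passage} of length $n$ is an orbit segment $z_0,\ldots,z_n$ in $\dd_3^2$. By the graph transform, for each $(X,Y)\in\dd_3^2$ there is a unique passage with $\eta(z_0)=Y$ and $\xi(z_n)=X$, and it depends holomorphically on $(\la,X,Y)$. The sum of $\abs\xi+\abs\eta$ along a passage is bounded, so
\begin{equation}\label{eq:passage}
\xi(z_0)=u^{-n}X\alpha_n(X,Y),\qquad\eta(z_n)=s^nY\beta_n(X,Y),
\end{equation}
where $\alpha_n,\beta_n$ are uniformly close to $1$. Their derivatives are therefore small on $\dd_2^2$.

Suppose that $p$ has a homoclinic tangency at $\lo$. We move it along its orbit to a point $(\xi_*,0)\in\dd^2_{1/2}$, and fix an iterate $g=f^m$ sending this point into $\set0\times\dd_{1/2}$. On a small bidisk $N$ centered at $(\xi_*,0)$ we write $g=(g_1,g_2)$ and $h(\la,\xi)=g_1(\xi,0)$. Then $h(\lo,\cdot)$ has a single zero $\xi_*$, of finite order $q\geq2$. For $\la$ near $\lo$, $h(\la,\cdot)$ has $q$ zeros $\xi_1,\ldots,\xi_q$, and the locus of the tangency is
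$$H=\set{\delta=0},\quad\text{where}\quad\delta(\la)=\prod_{\nu=1}^q\partial_\xi h(\la,\xi_\nu).$$
At every nearby point of $H$ there is a tangency whose locus is contained in $H$.

\section{A quantitative transversality theorem}\label{sec:transversality}

Put $\Delta_n=\norm{Df^n}/\norm{Df^ne^u}\geq1$. On the unit sphere, the maximal modulus of each coordinate in the basis $(e^u,e^s)$ is $1/\sigma$. Hence
\begin{equation}\label{eq:Delta}
\abs{\sigma\Delta_n-1}\leq\frac{\norm{Df^ne^s}}{\norm{Df^ne^u}},\quad\text{and}\quad\Delta_n\to\frac1\sigma\quad\mu\text{-a.e.}
\end{equation}

\begin{thm}\label{thm:transversality}
There are constants $C,c>0$, locally uniform in $\la$, such that
$$\mu\set{\sigma<\e}\leq C\e^c\quad\text{for all }\e>0,\qquad\int\log\sup_n\Delta_n\,d\mu\leq C.$$
Moreover, as $i,j\to\infty$, the joint law under $\mu_{i,j}$ of a point and of the tangent lines to the unstable and stable curves through it converges to the law of $(z,\cc e^u,\cc e^s)$ under $\mu$.
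\end{thm}

Estimates of the same nature were recently obtained by De Th\'elin, Dinh and Kaufmann \cite{ddk}. We give a direct proof of the version we need. It combines the subdivision argument of \cite{isect}, the area argument of Briend and Duval \cite{briend-duval}, and the following quantitative form of the generic transversality proved in \cite[Lemma 6.4]{bls} and \cite[\S 3]{supports}.

\begin{lem}\label{lem:zeros}
Let $(h_w)_{w\in E}$ be holomorphic functions $\dd\to\dd$ with pairwise disjoint graphs, indexed by $w=h_w(0)$. Let $\nu$ be a measure on $E$ giving mass at most $Br^\gamma$ to disks of radius $r$. Denote by $n_\e(w)$ the number of zeros $t\in\dd_{1/2}$ of $h_w$ with $\abs{h_w'(t)}<\e$, counted with multiplicity. Then $\int n_\e\,d\nu\leq CB\e^c$, where $C$ and $c$ depend only on $\gamma$.
\end{lem}

\begin{proof}
By Jensen's formula $n_\e(w)\leq\log_2(1/\abs w)$, so we may assume that $\e$ is small. Put $h_w\equiv w$ for $\abs w\geq1$, and extend the family to a holomorphic motion of $\cc$ by S\l odkowski's theorem \cite{slodkowski}. For $\abs t\leq0.9$ the map $w\mapsto h_w(t)$ is $L$-quasiconformal, with $L=19$, and is the identity outside $\dd$. Define $Q:\dd\to\dd$ by $h_{Q(t)}(t)=0$. Then $Q(0)=0$, and for $w\in\dd$ and $\abs t\leq0.9$,
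\begin{equation}\label{eq:holder}
C^{-1}\abs{Q(t)-w}^L\leq\abs{h_w(t)}\leq C\abs{Q(t)-w}^{1/L}.
\end{equation}
It is classical that $Q$ is $L$-quasiregular on $\dd_{0.9}$ (the idea goes back to \cite{douady-hubbard}). For a smooth motion with Beltrami coefficient $b_t$, differentiation gives $\bar\partial Q=-b_t(Q)\overline{\partial Q}$, and the general case follows by smoothing $b_t$ in $w$. If $Q$ is constant, then $n_\e(w)=0$ for $w\neq0$. Otherwise $Q=Q_1\circ\phi$, where $\phi:(\dd_{0.9},0)\to(\dd,0)$ is an $L$-quasiconformal homeomorphism and $Q_1:\dd\to\dd$ is holomorphic. The set $\phi(\dd_{3/4})$ lies in a fixed compact subset of $\dd$.

Let $\rho=C_1\e^{1/L}$, with $C_1$ large. Let $t_0$ be a zero counted by $n_\e(w)$, and let $V$ be its component in $\set{t\in\dd_{3/4},\ \abs{Q(t)-w}<\rho}$. Suppose that $V\Subset\dd_{3/4}$ and that $V$ contains no branch point of $Q$. Then $Q$ is injective on $V$, so $t_0$ is the only zero of $h_w$ in $V$. It is simple, since on a small circle about $t_0$ the non-vanishing functions $h_w(\tau t)-h_{Q(t)}(\tau t)$, $0\leq\tau\leq1$, join $w-Q$ to $h_w$. By \eqref{eq:holder}, $\abs{h_w}\geq C^{-1}\rho^L$ on $\partial V$. The Schwarz lemma, applied to the inverse of $h_w$, gives $\abs{h_w'(t_0)}\geq C^{-1}\rho^L>\e$, a contradiction.

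Therefore either $w$ is within $\rho$ of the image of a branch point in $\dd_{3/4}$, or $V$ contains a path from $\dd_{1/2}$ to $\set{\abs t=0.7}$. In the second case $\abs{h_w}\leq C\rho^{1/L}$ on this path. By Beurling's estimate of harmonic measure, $\abs w=\abs{h_w(0)}\leq\rho_1$, where $\rho_1=C\rho^c$.

The points with $\abs w\leq\rho_1$ contribute at most $CB\rho_1^{\gamma/2}$ to the integral. If $n_\e(w)>0$ for some $\abs w>\rho_1$, then $\abs{Q_1'}>\rho_1$ somewhere in a fixed compact subset of $\dd$. By Jensen's formula, $Q$ then has $O(\abs{\log\rho_1})$ branch points in $\dd_{3/4}$. So the remaining points contribute at most $CB\rho^\gamma\abs{\log\rho_1}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transversality}]
Let $\pi_\pm=x\pm y$ and $0<r\leq1$. Tile a large disk in $\cc$ by $O(r^{-2})$ squares $S$ of side $r$, and let $S^*$ be the concentric disk of radius $4r$. Let $\Gamma$ be a stable or unstable curve, and $\pi\in\set{\pi_+,\pi_-}$. A {\em sheet} of $\Gamma$ over $(\pi,S)$ is a component of $\Gamma\cap\pi^{-1}(S^*)$ on which $\pi$ is injective. Its {\em core} is the part lying over $S$. Sheets are uniformly bounded graphs over $S^*$, so their slope is $O(1/r)$ over $\frac12S^*$.

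We first claim that the points which are not in the core of an unstable sheet have $\mu_{i,j}$-measure $O(r^\gamma)$. Let $\Gamma$ be an unstable curve of generation $i$. The polynomial $\pi|_\Gamma$ has fewer than $d^i$ critical points. By the Riemann-Hurwitz formula, the degrees of all components over the various $S^*$ which are not sheets add up to $O(d^i)$. For a cube $\mathsf C=S_+\times S_-$ in the coordinates $(\pi_+,\pi_-)$, let $\Gamma_{\mathsf C}$ be the part of $\Gamma\cap(S_+^*\times S_-^*)$ that lies on no sheet over $(\pi_+,S_+)$ or $(\pi_-,S_-)$. It is a closed curve in $S_+^*\times S_-^*$. Adding the areas of the two projections, we get $\sum_{\mathsf C}\area(\Gamma_{\mathsf C})\leq Cr^2d^i$. Integrating by parts against a cutoff function, we also get
$$\int_{\Gamma_{\mathsf C}\cap\mathsf C}dd^cG_j^+\leq Cr^{\gamma-2}\area(\Gamma_{\mathsf C}).$$
The claim follows by summing over $\mathsf C$ and averaging over $\Gamma$. It holds likewise for stable sheets.

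\medskip

Next we estimate the angle between the two curves. The stable sheets of generation $j$ over a given $(\pi,S)$ are disjoint graphs $\pi'=\varphi(\pi)$, where $\pi'$ is the other projection. They carry a measure $\nu$, namely $d^{-j}$ times the average over $\zeta$ of the counting measure. On each line $\set{\pi=\text{const}}$, it is dominated by the slice of $dd^cG_j^+$.

Cover the core of an unstable sheet by $O(r^{-2})$ sets $\psi(\dd_{1/2})$, where $\psi:\dd\to\cc^2$ parameterizes the sheet over a disk of radius $cr^2$. Then $\norm{\psi'}\leq Cr$, and for $c$ small, $\pi\psi(\dd)\subset\frac12S^*$ whenever $\pi\psi(\dd)$ meets $S$. Up to a constant factor, the functions $\pi'\psi-\varphi(\pi\psi)$ satisfy the assumptions of Lemma \ref{lem:zeros}, with $B=O(1)$. An intersection at which the sine of the angle is less than $\e$ gives a zero with derivative $O(\e)$. Each unstable curve has $O(r^{-2}d^i)$ sheets. So the $\mu_{i,j}$-measure of the set of such intersections is at most
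$$Cr^\gamma+Cr^{-6}\e^c.$$
Taking for $r$ a small power of $\e$, we obtain a bound of the form $C\e^c$.

\medskip

Now let $e$ be the unit tangent vector to the unstable curves, and let $n\leq i$. The images under $f^{-n}$ of the sheets of $\Gamma$ over $(\pi,S)$ are disjoint and uniformly bounded, and they lie on a curve of generation $i-n$. So their total area is $O(d^{i-n})$. If $\norm{Df^{-n}e}>d^{-n/4}$ somewhere on the core of a sheet, then by the mean value inequality its image has area at least $cr^2d^{-n/2}$. The mass of $dd^cG_j^+$ on a core is bounded. Choosing $r=d^{-n/10}$, we conclude that
\begin{equation}\label{eq:contraction}
\mu_{i,j}\set{\norm{Df^{-n}e}>d^{-n/4}}\leq Cr^\gamma+Cr^{-4}d^{-n/2}\leq Ce^{-cn}.
\end{equation}
The same holds for $Df^n$ along the stable curves.

Consider any limit of the joint laws in the statement. It projects to $\mu$, and it inherits these bounds, since they concern open sets. By the Borel-Cantelli lemma, almost surely the first line is contracted in the past and the second in the future. So they are the Oseledets lines. This proves the convergence, and the bound on $\mu\set{\sigma<\e}$.

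Finally, by \eqref{eq:contraction} and the invariance of $\mu$, the set $\set{\norm{Df^ne^s}>\norm{Df^ne^u}}$ has measure $O(e^{-cn})$. The ratio of these two norms is at most $C^n$. With \eqref{eq:Delta}, this bounds $\int\log\sup\Delta_n\,d\mu$.
\end{proof}

\section{A minimum principle for the angle}\label{sec:principle}

Let $U\subset\La$ be open and $\lo\in U$. A compactly supported probability measure $\jm$ on $U$ is a {\em $\chi$-Jensen measure} for $\lo$ if
$$(v-\chi)(\lo)\leq\int(v-\chi)\,d\jm$$
for every continuous psh function $v$ on $U$. A {\em weight} over $U$ is a continuous psh function $\theta$ defined near $\hK\cap(U\times\cc^2)$. We associate to it the Borel function
$$\Psi_\theta(\la)=\int\log\Big(1+\frac{e^\theta}{\sigma}\Big)d\mu_\la.$$

\begin{prop}\label{prop:principle}
If $\jm$ is a $\chi$-Jensen measure for $\lo$ and $\theta$ is a weight, then $\Psi_\theta(\lo)\leq\int\Psi_\theta\,d\jm$.
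\end{prop}

\begin{proof}
Fix integers $n,M\geq2$, and put $z_i=f^{ni}(z)$. We allow the product $Df^{nM}(z)$ to be cut at any of the points $z_i$, at the price $e^{\theta(z_i)}$. That is, we define
$$Z(\la,z)=\sum_{j\geq0}\ \sum_{0=i_0<i_1<\cdots<i_{j+1}=M}\ \prod_{\nu=1}^je^{\theta(z_{i_\nu})}\prod_{\nu=0}^j\norm{Df^{n(i_{\nu+1}-i_\nu)}(z_{i_\nu})}.$$
The function $\log Z$ is continuous and psh near $\hK$. By (H1), $v=\frac1{nM}\int\log Z\,d\mu_\la$ is continuous and psh on $U$. Let $\underline\Delta_n=\inf_{l\geq n}\Delta_l$ and $\overline\Delta_n=\sup_{l\geq n}\Delta_l$. The growth of $e^u$ is multiplicative along orbits, so
$$\prod_{i=1}^{M-1}\big(1+e^\theta\underline\Delta_n\big)(z_i)\leq\frac{Z(\la,z)}{\norm{Df^{nM}e^u(z)}}\leq\overline\Delta_n(z)\prod_{i=1}^{M-1}\big(1+e^\theta\overline\Delta_n\big)(z_i).$$
We take logarithms and integrate. Since $\int\log\norm{Df^{nM}e^u}d\mu=nM\chi$, Theorem \ref{thm:transversality} gives
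$$(M-1)\int\log(1+e^\theta\underline\Delta_n)\,d\mu\leq nM(v-\chi)\leq C+(M-1)\int\log(1+e^\theta\overline\Delta_n)\,d\mu$$
on $\set\lo\cup\supp(\jm)$. Apply the defining inequality of $\jm$ to $v$, and let $M\to\infty$. This yields
$$\int\log(1+e^\theta\underline\Delta_n)\,d\mu_\lo\leq\iint\log(1+e^\theta\overline\Delta_n)\,d\mu_\la\,d\jm(\la).$$
Now let $n\to\infty$. By \eqref{eq:Delta} and Theorem \ref{thm:transversality}, dominated convergence applies on both sides.
\end{proof}

Let $B\subset\La$ be a coordinate ball. We say that a closed subset $F\subset B$ is {\em $\chi$-maximal} if there is no point $\lo\in F$ and no continuous psh function $v$ near $\lo$ such that $(v-\chi)|_F$ has a strict local maximum at $\lo$. Such a set has no isolated point. If $(dd^c\chi)^{\dim\La}=0$ on $B$, then $B$ itself is $\chi$-maximal, by the comparison principle \cite{bedford-taylor}. The next lemma is the usual duality argument for Jensen measures.

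\begin{lem}\label{lem:jensen}
Let $F$ be $\chi$-maximal, let $\Omega\Subset U\subset B$ be open sets, and let $\lo\in F\cap\Omega$. Then $F\cap\partial\Omega$ carries a $\chi$-Jensen measure for $\lo$.
\end{lem}

\begin{proof}
Let $v$ be continuous and psh on $U$, and suppose that $(v-\chi)(\lo)>\sup_{F\cap\partial\Omega}(v-\chi)$. For small $\e$, the maximum of $v+\e\norm\la^2-\chi$ on $F\cap\overline\Omega$ is attained at some $\la_1\in\Omega$. Then the psh function $v+\e\norm\la^2-\e\norm{\la-\la_1}^2$ contradicts the maximality of $F$.

Thus $F\cap\partial\Omega\neq\emptyset$, and the convex set formed by the functions $v-\chi-(v-\chi)(\lo)$ is disjoint from the open cone of negative functions in $C^0(F\cap\partial\Omega)$. A separating linear form, suitably normalized, is the required measure.
\end{proof}

\section{The angle near a homoclinic tangency}\label{sec:tangency}

In this section we prove Theorem \ref{thm:criterion}. The point is to construct weights for which $\Psi_\theta$ jumps along the locus of a tangency.

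\begin{prop}\label{prop:jump}
Suppose that $f_\lo$ has a homoclinic tangency, with locus $H$. There are a neighborhood $U$ of $\lo$, constants $C_0,\kappa>0$, weights $\theta_n$ over $U$ and positive multiples $\psi_n$ of $\Psi_{\theta_n}$ such that
$$0\leq\psi_n\leq C_0\ \text{ on }U,\qquad\liminf\psi_n(\lo)\geq\kappa,\qquad\limsup\psi_n\leq\kappa/2\ \text{ on }U\setminus H.$$
\end{prop}

These weights will be concentrated on sets of exponentially small measure, where Theorem \ref{thm:transversality} does not locate the Oseledets directions. So we first control these directions in thin tubes. We work in the coordinates $(\xi,\eta)$ of \S\ref{sec:prel}, at a fixed parameter.

\begin{lem}\label{lem:slope}
There are $R,C,r_0>0$ with the following property. Let $r<r_0$, let $\xi_0:\dd_2\to\dd_{r_0}$ be holomorphic, and put $\tilde\xi=\xi-\xi_0(\eta)$. Then
$$\int_{\set{|\tilde\xi|<r,\ \abs\eta<1/2}}\log^+\Big(r^{1-\gamma/2}\frac{\abs{d\eta(e^u)}}{|d\tilde\xi(e^u)|}\Big)d\mu\leq C\max_{|\tilde\xi|\leq Rr,\ \abs\eta\leq1}G^+.$$
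The symmetric statement holds for $e^s$ and $G^-$.
\end{lem}

\begin{proof}
The function $G^-$ does not vanish identically near $p$ in $W^s(p)$, for otherwise $W^s(p)$ would be a bounded entire curve. So there are $\eta_0\in\dd_{0.1}$ and $\rho>0$ such that, if $r_0$ is small, the unstable curves of large generation $i$ avoid $\{|\tilde\xi|\leq\rho,\ \abs{\eta-\eta_0}\leq\rho\}$. Let $\Gamma$ be the part of such a curve in $\{|\tilde\xi|<\rho,\ \abs\eta<1\}$. The function
$$b=\log\frac{0.7}{\abs{\eta-\eta_0}}$$
is harmonic on $\Gamma$ and bounded above by a constant $b_0$. It exceeds $0.1$ when $\abs\eta\leq1/2$, and it is less than $-0.1$ when $\abs\eta\geq0.9$. As in the Oka inequality of \cite{oka}, we use $b$ to build cutoff functions whose Laplacian is bounded below by a multiple of $-dd^c|\tilde\xi|^2$.

Denote by a prime the derivative with respect to the polynomial parameterization $z(t)$ of the curve. Put $\e=r^{1-\gamma/2}$, and consider the subharmonic functions
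$$\phi_0=\log\norm{z'},\qquad\phi=\log\max(|\tilde\xi'|,\e\abs{\eta'}).$$
The total mass of $dd^c\phi_0$ is less than $d^i$. For a suitable constant, $v=\phi_0-\phi+C$ is non-negative, and $v|\tilde\xi'|^2\leq C\norm{z'}^2$. For a large constant $C_1$, the function $\Theta=(b+0.1-C_1|\tilde\xi|^2)^+$ has compact support in $\Gamma$, and $dd^c\Theta\geq-C_1dd^c|\tilde\xi|^2$. Hence
\begin{equation}\label{eq:class}
\int_\Gamma\Theta\,dd^c\phi=\int_\Gamma\Theta\,dd^c\phi_0-\int_\Gamma v\,dd^c\Theta\leq Cd^i+C\area(\Gamma)\leq Cd^i.
\end{equation}

Fix $R>1$ with $R^2>20b_0$. Let $M$ be any number larger than the maximum in the statement, and take $j$ so large that $G_j^+<M$ on the same set. Define
$$W=\big(G_j^+/M-1+20b-|\tilde\xi/r|^2\big)^+$$
where $|\tilde\xi|\leq Rr$, and $W=0$ elsewhere on $\Gamma$. This function is continuous and bounded, and its support lies in $\Sigma=\{|\tilde\xi|\leq Rr,\ b\geq0\}$. For small $r_0$ we have $W\leq C\Theta$. Moreover $W>0$ on $\Sigma_0=\{|\tilde\xi|<r,\ \abs\eta<1/2\}$, so
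$$dd^cW\geq M^{-1}\mathbf 1_{\Sigma_0}dd^cG_j^+-r^{-2}\mathbf 1_\Sigma\,dd^c|\tilde\xi|^2.$$
Since $\Gamma$ avoids $\set{\eta=\eta_0}$, $\tilde\xi$ is constant on none of its components. Let $w=\phi-\log|\tilde\xi'|=\log^+(\e|\eta'/\tilde\xi'|)$. Then $dd^cw\leq dd^c\phi$, so by \eqref{eq:class}, $\int w\,dd^cW=\int W\,dd^cw\leq Cd^i$. As $w|\tilde\xi'|^2\leq\e^2\abs{\eta'}^2$, we obtain
$$\frac1M\int_{\Gamma\cap\Sigma_0}w\,dd^cG_j^+\leq Cd^i+r^{-\gamma}\int_{\Gamma\cap\Sigma}dd^c\abs\eta^2.$$
Divide by $d^i$ and average over $\Gamma$. The last integral becomes $\int_\Sigma dd^cG_i^-\wedge dd^c\abs\eta^2$. It is $O(r^\gamma)$, by H\"older continuity on the disks $\set{\eta=\text{const}}$. Thus $\int_{\Sigma_0}w\,d\mu_{i,j}\leq CM$. We conclude by the last assertion of Theorem \ref{thm:transversality} and lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jump}]
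We use the notation $N,g=f^m,h,q$ of \S\ref{sec:prel}. For large $n$, let $l=l(n)$ be an integer such that $\abs s^n\asymp\abs u^{-l}$ at $\lo$. Note that $l\asymp n$. Let $E_n$ be the set of $z\in N$ such that $f^{-n}(z),\ldots,z$ and $g(z),\ldots,f^l(g(z))$ all lie in $\dd^2$. On $E_n$, define
$$X=\xi\circ f^l\circ g,\qquad Y=\eta\circ f^{-n}.$$
By \eqref{eq:passage}, at a point $(\xi,\eta)\in E_n$ we have
\begin{equation}\label{eq:XY}
\eta=s^nY\beta_n(\xi,Y),\qquad g_1=u^{-l}X\alpha_l(X,g_2).
\end{equation}
Hence, for $\la$ near $\lo$ and $n$ large, $E_n\Subset N$ and $\Pi=(X,Y):E_n\to\dd^2$ is proper. Its fiber over $0$ is $\set{\eta=g_1=0}$, so it has degree $q$. We put $E_n'=\Pi^{-1}(\overline\dd_{1/4}^2)$.

\medskip

\noindent{\em Step 1: the measure on $E_n$.} Let $g^+(X)=G^+(X,0)$ and $g^-(Y)=G^-(0,Y)$. The functions $U^+=d^{l+m}G^+$ and $U^-=d^nG^-$ satisfy $U^\pm=g^\pm\circ\Pi+o(1)$ on $E_n$, uniformly in $\la$. If $\varphi$ is a test function on $\dd^2$, then
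$$\int\Pi^*\varphi\,dd^cU^+\wedge dd^cU^-=\int U^+\,\Pi^*(dd^c\varphi)\wedge dd^cU^-.$$
Dominating $\pm dd^c\varphi$ by a positive test form and integrating by parts, we see that the measure $\Pi^*(dd^c\varphi)\wedge dd^cU^-$ has bounded mass. So we can replace $U^+$ by $g^+\circ\Pi$, and then likewise $U^-$ by $g^-\circ\Pi$, with error $o(1)$. Therefore
\begin{equation}\label{eq:mass}
\Pi_*\big(d^{n+l+m}\mu|_{E_n}\big)\to q\,dd^cg^+\otimes dd^cg^-,\qquad\mu(E_n')\leq Cd^{-n-l},
\end{equation}
with $C$ uniform near $\lo$. A sequence of subsets of $E_n'$ will be called {\em negligible} if their measure is $o(d^{-n-l})$.

\medskip

\noindent{\em Step 2: the directions on $E_n'$.} Fix a parameter $\la$ which is either equal to $\lo$, or close to $\lo$ and outside $H$. In this step the constants may depend on $\la$. We claim that outside a negligible set,
\begin{equation}\label{eq:directions}
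\abs{d\eta(e^u)}\leq e^{-cn}\quad\text{and}\quad\abs{dg_1(e^s)}\leq e^{-cn}.
\end{equation}
By symmetry it is enough to prove the first inequality.

Use $(\xi,Y)$ as coordinates for the endpoints of passages of length $n$. If $\la=\lo$, put $\hat\xi(Y)=\xi_*$ and $\varrho=\abs u^{-l/q}$. If $\la\notin H$, put $\varrho=\abs u^{-l}$, and let $\hat\xi(Y)$ be any of the $q$ holomorphic solutions of $g_1(\xi,s^nY\beta_n(\xi,Y))=0$. In both cases $|\hat\xi'|\leq C\abs s^n$, and by \eqref{eq:XY} the set $E_n$ is covered by the tubes $|\xi-\hat\xi(Y)|\leq C\varrho$, $\abs Y\leq1$. Conversely, on such a tube, whatever the constant $C$, we have $g_1=O(\abs u^{-l})$. The orbit of $g(z)$ then stays in the chart for $l-O(1)$ steps, so $G^+=O(d^{-l})$ on the tube.

At the start of the passage, the first coordinate is $\Xi(\xi,Y)=u^{-n}\xi\alpha_n(\xi,Y)$. Apply Lemma \ref{lem:slope} with $\xi_0(Y)=\Xi(\hat\xi(Y),Y)$ and $r=C\abs u^{-n}\varrho$. Its right-hand side is $O(d^{-n-l})$, and $\abs{\log r}\asymp n$. By Markov's inequality and the invariance of $\mu$, outside a negligible set the unstable direction satisfies
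$$\abs{dY}\leq r^{\gamma/4-1}\big|d\big(\Xi(\xi,Y)-\Xi(\hat\xi(Y),Y)\big)\big|\leq Cr^{\gamma/4}\varrho^{-1}\big(\abs{d\xi}+(\varrho+\abs s^n)\abs{dY}\big).$$
In a fixed neighborhood of $\lo$ we have $\abs s^n\abs u^l\leq C\abs u^{\gamma n/8}$, hence $\abs s^n/\varrho\leq Cr^{-\gamma/8}$. So the last term can be absorbed, and $\abs{dY}\leq Cr^{\gamma/4}\varrho^{-1}\abs{d\xi}$. By \eqref{eq:XY},
$$\abs{d\eta}\leq C\abs s^n(\abs{d\xi}+\abs{dY})\leq C(\abs s^n+r^{\gamma/8})\abs{d\xi}.$$
This proves \eqref{eq:directions}.

The sine of the angle between $\ker d\eta$ and $\ker dg_1$ is comparable to $\abs{\partial_\xi g_1}$. On $E_n$ this is bounded below if $\la\notin H$, and exponentially small if $\la=\lo$. Put $t=-\log\sigma\geq0$. We conclude that, on $E'_n$ minus a negligible set,
\begin{equation}\label{eq:t}
t=O(1)\ \text{ if }\la\notin H,\qquad t\geq c_0n\ \text{ if }\la=\lo,
\end{equation}
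for some $c_0>0$.

\medskip

\noindent{\em Step 3: the weights.} At $\lo$, choose $X_0,Y_0\in\dd_{0.01}$ with $g^+(X_0)>0$ and $g^-(Y_0)>0$. Let $\rho_+,\rho_-\leq0.01$ be their distances to $\set{g^+=0}$ and $\set{g^-=0}$, and put
$$\vartheta(X,Y)=\log\frac{\rho_+}{\abs{X-X_0}}+\log\frac{\rho_-}{\abs{Y-Y_0}}.$$
The points realizing these distances belong to $\supp(dd^cg^\pm)$, by the minimum principle. So $\vartheta$ vanishes at a point of $\dd_{1/4}^2$ in the support of $dd^cg^+\otimes dd^cg^-$.

On $\hK\cap E_n$ we have $g^\pm\circ\Pi=o(1)$. Thus, given $0<\e<1$, if $U$ is small enough and $n$ is large, each of the two terms of $\vartheta\circ\Pi$ is at most $\e/2$ on $\hK\cap E_n$ over $U$. It follows that $\vartheta\circ\Pi\leq\e$ there, and that $\vartheta\circ\Pi<-2$ if in addition $\max(\abs X,\abs Y)\geq1/4$. So for any $A>0$ we get a weight over $U$ by setting
$$\theta_n=An\max(\vartheta\circ\Pi,-1)\ \text{ on }E_n,\qquad\theta_n=-An\ \text{ elsewhere.}$$
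We define
$$\psi_n=\frac{d^{n+l}}n\Psi_{\theta_n}=\frac{d^{n+l}}n\int\log(1+e^{\theta_n+t})\,d\mu.$$

By Theorem \ref{thm:transversality}, the set $\set{t>An/2}$ contributes $O(ne^{-cAn/2})$ to the integral. The rest of the complement of $E_n'$ contributes at most $e^{-An/2}$. Fix $A>c_0$, independently of $\e$, so that both quantities are $o(d^{-n-l})$, uniformly near $\lo$. On $E_n'\cap\set{t\leq An/2}$ the integrand is $O(n)$. By \eqref{eq:mass}, the $\psi_n$ are uniformly bounded on $U$.

If $\la\in U\setminus H$, then \eqref{eq:t} gives $\limsup\psi_n(\la)\leq CA\e$, with $C$ as in \eqref{eq:mass}. At $\lo$, the integrand is at least $c_0n/2$ on $E_n'\cap\set{A\vartheta\circ\Pi>-c_0/2}$, outside a negligible set. By \eqref{eq:mass}, $\liminf\psi_n(\lo)\geq\kappa$ for some $\kappa>0$ independent of $\e$. It remains to choose $\e$ so that $CA\e\leq\kappa/2$.
\end{proof}

\begin{lem}\label{lem:descent}
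Let $H=\set{\delta=0}$ be the locus of a homoclinic tangency, with $\delta$ defined on the ball $B$. If $F\subset B$ is $\chi$-maximal, then so is $F\cap H$.
\end{lem}

\begin{proof}
Otherwise there are $\lo\in F\cap H$ and a continuous psh function $v$ near $\lo$ such that $w=v-\chi$ vanishes at $\lo$ and is negative at the other nearby points of $F\cap H$. Apply Proposition \ref{prop:jump} at $\lo$, shrinking $U$ so that this holds on $U$, and let $B'\Subset U$ be a ball centered at $\lo$. Choose $A>0$ such that $Aw<-C_0$ on $F\cap H\cap\partial B'$.

Let $\Omega=B'\cap\set{\abs\delta<\e}$. For small $\e$, we have $Aw\leq\kappa/4$ on $F\cap\overline\Omega$, and $Aw<-C_0$ on $F\cap\overline\Omega\cap\partial B'$. The rest of $\partial\Omega$ is disjoint from $H$. So, with $\psi=\limsup\psi_n$,
$$\psi+Aw\leq3\kappa/4\quad\text{on }F\cap\partial\Omega.$$
Let $\jm$ be the measure given by Lemma \ref{lem:jensen}. Then $\int w\,d\jm\geq0$. By Proposition \ref{prop:principle} and Fatou's lemma, $\int\psi\,d\jm\geq\kappa$. This is a contradiction.
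\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $H_1,\ldots,H_k$ be the loci of $k$ independent tangencies at $\lo$, and suppose that $T^k=0$ near $\lo$. In local coordinates, choose a small $k$-dimensional affine ball $B$ which meets $H_1\cap\cdots\cap H_k$ only at $\lo$. By slicing, $(dd^c\chi)^k$ vanishes on almost every nearby translate of $B$, and hence on $B$, since $\chi$ is continuous. Restrict the family to $B$. Then $B$ is $\chi$-maximal. Applying Lemma \ref{lem:descent} $k$ times, we find that $\set\lo$ is $\chi$-maximal, which is absurd.
\end{proof}

\section{Creating independent tangencies}\label{sec:main}

In this section the family is moderately dissipative. By (H4) and Theorem \ref{thm:criterion}, $\Bif=\supp(T)$. To prove Theorem \ref{thm:main} we create tangencies one at a time, using the variation of multipliers along the loci already constructed.

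For a saddle $p$ of $f_\lo$, of period $n$ and unstable multiplier $u_p$, consider the germ $\ell_p=\frac1n\log u_p$ at $\lo$. Put also $\ell_0=\log\Jac$. The {\em rank} at $\lo$ is the largest number of these germs whose differentials are generically independent.

\begin{lem}\label{lem:rank}
Let $\lo\in\Bif$, and let $j$ be the rank at $\lo$. Then the germs $\ell_p$ span a vector space of infinite dimension, and $T^{j+1}=0$ on $\La$.
\end{lem}

\begin{proof}
If the $\ell_p$ span a space of finite dimension, they all extend to a common ball $B\Subset\La$. Let $Z_p$ be the irreducible component of $\set{f^n_\la(z)=z}\subset B\times\cc^2$ through $(\lo,p)$. By analytic continuation, $e^{n\ell_p}$ is an eigenvalue of $Df^n$ at every point of $Z_p$. So the $\re\ell_p$ are uniformly bounded above. They are positive at $\lo$, hence equicontinuous by Harnack's inequality. Those with $\re\ell_p(\lo)>\chi(\lo)/2$ thus remain positive on a fixed smaller ball. Since $\abs{\Jac}<1$, the corresponding points persist there as saddles. By (H2), $\chi$ is a bounded limit of averages of these pluriharmonic functions. This contradicts $\lo\in\supp(T)$.

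For the second assertion, note that the rank is unchanged if we use the Jacobian and the traces of the saddles. Choose $j$ independent functions $t_1,\ldots,t_j$ among these. Marking the periodic points involved, we get an irreducible finite branched cover of $\La$. Its regular part $\La'$ is a connected manifold containing a copy of a neighborhood of $\lo$, and $t=(t_1,\ldots,t_j)$ is holomorphic on $\La'$.

Let $Z_n$ be the union of the irreducible components of $\set{f_\la^n(z)=z}\subset\La'\times\cc^2$ passing through saddles of $f_\lo$. By (H2), it has degree $d^n-o(d^n)$ over $\La'$. On $Z_n$ we have $d(\tr Df^n)\wedge dt_1\wedge\cdots\wedge dt_j=0$, since this holds near $\lo$ along one branch of each component. Hence, where $t$ is a submersion, the polynomial
$$\prod_{(\la,z)\in Z_n}\big(X-\tr Df^n_\la(z)\big)$$
is constant on the connected components of the fibers of $t$. By (H2), these polynomials determine $\chi(\la)$. Therefore
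\begin{equation}\label{eq:fibers}
\chi\text{ is locally constant on the fibers of }t,\text{ wherever }t\text{ is a submersion.}
\end{equation}
So $T^{j+1}$ vanishes outside a proper analytic set. It vanishes everywhere because $\chi$ is continuous.
\end{proof}

The next two lemmas are versions of classical constructions. The first one uses the creation of sinks near a tangency; see \cite{gavosto} for the complex case.

\begin{lem}\label{lem:sinks}
If a ball $B\subset\La$ meets $\Bif$, then $\Bif\cap B$ is not contained in a proper real analytic subset $\mathcal R$ of $B$.
\end{lem}

\begin{proof}
Suppose it is. By (H4) there is a non-persistent tangency at some $\lo\in B$. Take a generic complex line through $\lo$, and in it a small disk $D$ centered at $\lo$. Then $\delta$ vanishes on $\overline D$ only at $\lo$. Near $\lo$, the set $\mathcal R\cap D$ consists of at most finitely many arcs issuing from $\lo$. So for small $D$, no component of $D\setminus\mathcal R$ is relatively compact in $D$.

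Consider the points $z=(\xi,\eta)\in N$ such that $g(z)$ starts a passage of length $n$ ending at $z$. They are fixed by $f^{n+m}$, and they are the solutions of
$$g_1=u^{-n}\xi\alpha_n(\xi,g_2),\qquad\eta=s^ng_2\beta_n(\xi,g_2).$$
For large $n$ there are $q$ solutions, counted with multiplicity, and they are close to the points $(\xi_\nu,0)$. Let $a_n=\partial_X(X\alpha_n)$, which is close to $1$. Differentiating \eqref{eq:passage} gives $a_nu^{-n}Df^n=\mathrm{diag}(1,0)+o(1)$ along the passage. Hence $a_nu^{-n}\tr Df^{n+m}(z)=\partial_\xi g_1(z)+o(1)$.

The product of these quantities over the $q$ solutions is holomorphic in $\la$, and converges to $\delta$ uniformly on $\overline D$. By Hurwitz's theorem, one of the traces vanishes somewhere in $D$, and this gives a sink. Near $\partial D$ all the traces are large, so all the solutions are saddles. Thus the set $\Omega$ of parameters in $D$ at which some solution is a sink is open, non-empty and relatively compact. Its boundary lies in $\Bif$, hence in $\mathcal R$. So $\Omega$ contains a component of $D\setminus\mathcal R$, a contradiction.
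\end{proof}

The second one says that $\log\abs s/\log\abs u$ is a modulus of a persistent tangency; compare \cite{gst, degenerate}.

\begin{lem}\label{lem:modulus}
Consider a family over a disk, with a saddle having a homoclinic tangency that persists with constant order. If $\log\abs s/\log\abs u$ is not constant, then some parameter has a non-persistent homoclinic tangency.
\end{lem}

\begin{proof}
Choose $\lo$ where the differential of this ratio is non-zero, and let $-\varkappa$ be its value there. Then $\phi=\log s+\varkappa\log u$ satisfies $\re\phi(\lo)=0$ and $\phi'(\lo)\neq0$. By assumption $h=h_0\cdot(\xi-\xi_*(\la))^q$, where $h_0$ does not vanish and $q\geq2$.

By (H3) and the inclination lemma, $W^u(p)$ contains a graph over the $\xi$-axis which is disjoint from this axis. By \eqref{eq:passage}, its iterates contain graphs $\eta=s^na_n(\la,\xi)$ with $\abs{a_n}\asymp1$. Likewise $W^s(p)$ contains graphs $\xi=u^{-l}b_l(\la,\eta)$ with $\abs{b_l}\asymp1$. Take $l=\lfloor\varkappa n\rfloor$, and intersect in $N$ the first graph with the preimage of the second under $g$. Since $\partial_\eta g_1\neq0$ at the tangency, the equation has the form
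\begin{equation}\label{eq:secondary}
h_0\cdot(\xi-\xi_*)^q+s^n\tilde a(\la,\xi)-u^{-l}\tilde b(\la,\xi)=0,\qquad|\tilde a|\asymp|\tilde b|\asymp1.
\end{equation}

Let $\omega(\la)$ be a logarithm of $s^nu^l\tilde a/\tilde b$ at $\xi=\xi_*(\la)$. Then $\omega=n\phi+O(1)$ near $\lo$. So for large $n$, $\omega$ maps some small topological disk $D_n$ univalently onto a disk of radius $1/2$ centered at a point of $2\pi i\mathbb Z$. For $\la\in\partial D_n$, Rouch\'e's theorem shows that the $q$ roots of \eqref{eq:secondary} are simple and given by
$$\xi-\xi_*=\big(u^{-l}(1-e^\omega)\tilde b/h_0\big)^{1/q}(1+o(1)),$$
where $\tilde b$ and $h_0$ are evaluated at $\xi_*$. They are cyclically permuted as $\la$ runs along $\partial D_n$. Hence there is a multiple root for some $\la\in D_n$. This tangency does not persist, since the roots are simple on $\partial D_n$.
\end{proof}

\begin{prop}\label{prop:many}
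Let $\lo\in\Bif$, and let $j$ be the rank at $\lo$. For $1\leq k\leq j$, every neighborhood of $\lo$ contains a parameter with $k$ independent homoclinic tangencies.
\end{prop}

\begin{proof}
By Lemma \ref{lem:rank}, we can choose saddles $p_1,\ldots,p_M$, persisting on a small ball $B$ about $\lo$, such that $L=(\ell_0,\ell_{p_1},\ldots,\ell_{p_M})$ has generic rank $j$ and $L(B)$ lies in no affine subspace of dimension $j$. Let $\mathcal R$ be the real analytic subset of $B$ where the image of $dL_\la$ and the vector $\re L(\la)$ span a complex space of dimension at most $j$.

We claim that $\mathcal R\neq B$. Otherwise, by polarizing the vanishing minors, we could replace $\re L(\la)$ in this condition by $L(\la)+\overline{L(\la')}$, for arbitrary $\la,\la'\in B$. Fixing $\la$ where $dL$ has rank $j$, we would find that $L(B)$ lies in an affine subspace of dimension $j$.

Put $\rho_i=\re\ell_{p_i}/\re\ell_0$. Let $V\subset B\setminus\mathcal R$ be a complex submanifold on which all the $\rho_i$ are constant. Then $d\ell_{p_i}=\rho_i\,d\ell_0$ on $V$, so $dL$ maps the tangent spaces of $V$ into $\cc\re L$. By the definition of $\mathcal R$, these spaces lie in $\ker dL$, which has codimension $j$. Thus {\em on any submanifold of $B\setminus\mathcal R$ of codimension less than $j$, some $\rho_i$ is non-constant}. For the saddle $p_i$ we have $\log\abs s/\log\abs u=1/\rho_i-1$.

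\medskip

We now show by induction on $k\leq j$ that $B\setminus\mathcal R$ contains a parameter with $k$ independent tangencies. For $k=1$ this follows from Lemma \ref{lem:sinks} and (H4). Suppose it holds for some $k<j$, and let $V=\set{\delta_1=\cdots=\delta_k=0}$ be the intersection of the loci. Take a small polydisk in $B\setminus\mathcal R$, centered at a smooth point of $V$, in which $V$ is a coordinate subspace of codimension $k$. Some $\rho_i$ is non-constant on $V$ near the center.

Let $p$ be the saddle of the first tangency. By (H3) and the inclination lemma, the two local pieces of $W^u(p)$ and $W^s(p)$ that define $\delta_1$ are limits of pieces of $W^u(p_i)$ and $W^s(p_i)$. After shrinking the polydisk, the convergence is uniform in $\la$. Let $\delta_1'$ be the function associated with such an approximating pair, so that $\delta_1'$ is close to $\delta_1$. By the persistence of proper intersections,
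$$V'=\set{\delta_1'=\delta_2=\cdots=\delta_k=0}$$
is, in a slightly smaller polydisk, a non-empty branched cover of $V$ which is close to $V$. So $\rho_i$ is non-constant on each irreducible component of $V'$.

Near a generic point, $V'$ is smooth and $p_i$ has a homoclinic tangency of constant order along $V'$. Apply Lemma \ref{lem:modulus} to a small disk in $V'$ through this point on which $\rho_i$ is non-constant. We get a smooth point of $V'$ with a further tangency, whose locus does not contain the germ of $V'$. This parameter has $k+1$ independent tangencies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\lo\in\Bif$. Since $T^k\neq0$, Lemma \ref{lem:rank} shows that the rank at $\lo$ is at least $k$. By Proposition \ref{prop:many}, $\lo$ is a limit of parameters with $k$ independent tangencies, and these lie in $\supp(T^k)$ by Theorem \ref{thm:criterion}. Hence $\Bif\subset\supp(T^k)$. The reverse inclusion was noted in \S\ref{sec:prel}.
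\end{proof}

The proof also shows that the rank is the same at all points of $\Bif$, and that it equals the largest $k$ for which $T^k\neq0$.

\section{When $\La$ is the space of H\'enon maps}\label{sec:henon}

It remains to compute the rank for the maps $(x,y)\mapsto(P(x)-ay,x)$.

\begin{proof}[Proof of Theorem \ref{thm:henon}]
Fix $a$ with $0<\abs a<d^{-2}$, so that the parameter space is $\cc^{d-1}$. The fixed points correspond to the roots $x_i$ of $\Phi=P(x)-(1+a)x$, and their traces are $\Phi'(x_i)+1+a$.

We first check that these traces define an immersion at a generic parameter. Translating the variable if $d=2$, we can do so at $\Phi=x^d-1$. Under a variation $\dot\Phi$, of degree at most $d-2$, the variation of $\Phi'(x_i)$ is
$$\dot\Phi'(x_i)-\frac{\Phi''(x_i)}{\Phi'(x_i)}\dot\Phi(x_i)=\dot\Phi'(x_i)-\frac{d-1}{x_i}\dot\Phi(x_i).$$
If it vanishes for all $i$, the polynomial $x\dot\Phi'-(d-1)\dot\Phi$ has $d$ roots. So it is zero, and $\dot\Phi=0$.

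Next, let $V\subset\cc^{d-1}$ be an irreducible algebraic curve through a parameter where the traces define an immersion. Then some trace is a non-constant algebraic function on $V$, so it takes both very small and very large values. The corresponding fixed point is a sink at some parameters and a saddle at others. Thus the family over the normalization of $V$ bifurcates. In particular $\Bif\neq\emptyset$. Moreover, by (H4) and Theorem \ref{thm:criterion}, $\chi$ is not constant on $V$.

Let $\lo\in\Bif$, and suppose that the rank at $\lo$ is less than $d-1$. The cover $\La'$ and the map $t$ in the proof of Lemma \ref{lem:rank} are algebraic, and the fibers of $t$ have positive dimension. By \eqref{eq:fibers}, a generic parameter lies on an irreducible algebraic curve along which $\chi$ is constant. We have just seen that this is impossible. So the rank is $d-1$, and $T^{d-1}\neq0$ in the slice.

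When $a$ varies as well, the germ $\ell_0=\log a$ raises the rank at $\lo$ to $d$. Hence $T^d\neq0$. In both cases Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
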